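\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Subballistic transport for random monotone potentials]{Subballistic transport and polynomial localization length for random monotone potentials}
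\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a power-law improvement of the ballistic bound for the Anderson model in all dimensions and at all disorders, and a polynomial bound on its localization length on strips. The potential is a Maryland-type monotone function of independent phases, a class that includes the Gaussian and Cauchy distributions.
\end{abstract}
\maketitle

\section{Introduction and main results}

For ergodic Schr\"odinger operators on $\ell^2(\Z^d)$,
$$
(H(x)\psi)(n)=\sum_{|m-n|=1}\psi(m)+f(T^nx)\psi(n),
$$
the position of a particle grows at most linearly in time \cite{RS}. Periodic potentials attain this rate, whereas disorder is expected to reduce the motion to diffusion or to stop it. Better upper bounds are usually obtained through localization, or through the Green's function estimates that lead to it; for example, pure point spectrum excludes ballistic motion \cite{Simon90}. This approach gives nothing in the presence of extended states. On strips, where localization is known, it has also been hard to say on what length scale it sets in.

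Non-perturbative results are especially complete for monotone $f$. If $d=1$ and $T$ is an irrational rotation, localization holds at all couplings \cite{JK19,Kach}, and Jitomirskaya and Kachkovskiy \cite{JK24} established it up to the sharp arithmetic threshold; see also \cite{Cao,ShiWen} for long-range hopping and for quadratic phases. These works combine monotone dependence on the phase with tools specific to dimension one, while the results of \cite{CSZ,KPS} for $d>1$ require small hopping. It is natural to ask what monotonicity gives at arbitrary coupling in higher dimensions and on wide strips.

We study this question for independent phases. On a graph $\Lambda$ with vertex degrees at most $D$, let
\begin{equation}\label{eq_h}
(H\psi)(a)=\sum_{b\sim a}\psi(b)+V_a\psi(a),\qquad V_a=f(x_a),
\end{equation}
where the $x_a$ are independent and uniformly distributed on $(0,1)$. We write $H=\Delta+V$. As in \cite{JK24}, $f$ will be $\gamma$-monotone for some $\gamma>0$:
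\begin{equation}\label{eq_f1}
f(y)-f(x)\ge\gamma(y-x),\qquad 0<x<y<1.
\end{equation}
We also assume that it is of Maryland type:
\begin{equation}\label{eq_f2}
f\text{ is locally Lipschitz on }(0,1),\qquad f(0+)=-\infty,\quad f(1-)=+\infty.
\end{equation}
Equivalently, \eqref{eq_h} is the Anderson model with a single-site density $p$ such that
\begin{equation}\label{eq_p}
p\le\gamma^{-1},\qquad \operatorname*{ess\,inf}_{[-R,R]}p>0\quad\text{for every }R>0.
\end{equation}
Gaussian and Cauchy distributions of any width satisfy these conditions. Our first main result holds in every dimension.

\begin{theorem}\label{th_transport}
Let $\Lambda=\Z^d$, $d\ge1$, and assume \eqref{eq_f1}, \eqref{eq_f2}. For every $K>0$ there is $\sigma=\sigma(f,d,K)>0$ such that, for all $\chi\in C_c^\infty(-K,K)$ and $t\in\R$,
$$
\E\sum_{n\in\Z^d}|n|^2\,\bigl|\langle\delta_n,e^{-itH}\chi(H)\delta_0\rangle\bigr|^2\le C_\chi(1+|t|)^{2-\sigma}.
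$$
\end{theorem}

For the second, let $\Lambda=\Z\times S$, where $S$ is a graph with $W$ vertices. A solution of $H\psi=E\psi$ is a sequence of vectors $\psi_n\in\mathbb C^S$, and the transfer matrix $\Phi_N(E)$ maps $(\psi_1,\psi_0)$ to $(\psi_{N+1},\psi_N)$. The smallest non-negative Lyapunov exponent is
$$
L_W(E)=\lim_{N\to\infty}\frac1N\,\E\log s_W(\Phi_N(E)),
$$
where $s_W$ is the $W$th largest singular value. Its inverse is the localization length. Here we need in addition
\begin{equation}\label{eq_f3}
\sqrt p\in H^1(\R),\qquad \int|x|^\tau p(x)\,dx<\infty\quad\text{for some }\tau>0,
\end{equation}
which again holds for the Gaussian and Cauchy distributions.

\begin{theorem}\label{th_strip}
Assume \eqref{eq_f1}, \eqref{eq_f2}, \eqref{eq_f3}. For every $K>0$ there is $C=C(f,D,K)$ such that, for every cross-section $S$ as above,
$$
L_W(E)\ge(2W)^{-C},\qquad |E|\le K.
$$
\end{theorem}

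Both statements will be derived from one finite volume estimate. Let $\Lambda$ be finite, and let $X\colon\Lambda\to\R$ satisfy $|X_a-X_b|\le1$ for $a\sim b$. Up to a factor $i$, the current in the direction $X$ is the real antisymmetric matrix $v=[H,X]=[\Delta,X]$. The \emph{current measure} on $\R^2$ is
\begin{equation}\label{eq_sigma}
\Sigma=\frac1{|\Lambda|}\,\E\sum_{j,l}|\langle\psi_j,v\psi_l\rangle|^2\,\delta_{(E_j,E_l)},
\end{equation}
where $\{\psi_j\}$ is a real orthonormal basis of eigenvectors of $H$, with eigenvalues $E_j$. This is the measure that enters the Kubo formula, cf.\ \cite{KLM}. Ballistic transport corresponds to concentration of $\Sigma$ on the diagonal.

\begin{theorem}\label{th_current}
Assume \eqref{eq_f1}, \eqref{eq_f2}. For every $K>0$ there are $\sigma\in(0,1]$ and $C$, depending only on $f,D,K$, such that
$$
\Sigma\bigl\{(E,E')\colon|E-E_0|\le\rho,\ |E-E'|\le\ep\bigr\}\le C\rho\,(\ep/\rho)^\sigma
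$$
for all $\Lambda$ and $X$ as above, all $|E_0|\le K$, and $0<\ep\le\rho\le1$.
\end{theorem}

The conjectured behavior in Theorem \ref{th_transport}, for $d\ge3$ and weak disorder, is diffusive \cite[Problem 3]{Simon00}. Diffusion has been derived in scaling limits in which the time is tied to the disorder \cite{ESY}. For the uniform single-site law, recent preprints obtain absolutely continuous spectrum for $d\ge3$ at weak disorder \cite{OAI3} and pure point spectrum for $d=2$ \cite{OAI2}. Neither spectral statement implies an upper bound with a power below $2$, and we know of no earlier bound of this kind that holds for all times outside of the localization regime.

On strips, positivity of $L_W$ and localization are classical \cite{Lacroix,KS,GM}, and the localization length is predicted to be $O(W)$ \cite{Thouless}. The best published bound known to us is that of Bourgain \cite{Bourgain}, $L_W\ge C^{-W(\log W)^4}$; see also \cite{BGV}. Polynomial bounds are available for random band matrices \cite{Schenker,CPSS,Drogin}, whose blocks contain about $W^2$ independent entries. A slice of the Anderson model contains only $W$.

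We do not reach the conjectured exponents: our $\sigma$ is small and our $C$ is large. The proof also needs $p$ to be positive on the whole line, so bounded $f$, and in particular the uniform distribution, are not covered. The main ingredients are as follows.
\begin{enumerate}
\item We measure the dependence of an observable on the potential by its $H^{1/2}$ seminorm in each variable $V_a$, summed over all sites. For observables that resolve energies at scale $1/k$, this quantity is at most $Ck$ times the squared norm, up to a negligible error (Proposition \ref{prop_bernstein}). This is an analogue of the bound of total influence by degree in the analysis of Boolean functions \cite{OD}.
\item An almost conserved observable that is odd under time reversal must have a large seminorm (Lemma \ref{lemma_main}). The underlying fact, familiar from the Fermi golden rule and Kotani theory, is that a point scatterer reflects. Monotonicity enters here: as $x_a$ runs over $(0,1)$, the site $a$ passes through resonance exactly once. The $H^{1/2}$ seminorm is scale invariant, so this passage has the same effect however narrow the resonance is.
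\item The two estimates have the same order in $k$. Hence $\Sigma$ loses a fixed fraction of its mass at each dyadic step toward the diagonal.
\item On a strip, any power-law gain is enough to verify a finite volume criterion, in the spirit of \cite{ASFH}, at a length polynomial in $W$. We pass from a window of energies to a prescribed energy by a small shift of the potential, a Mermin--Wagner type device used for band matrices in \cite{Schenker,CPSS}.
\end{enumerate}

\section{Some preliminaries: spectral averaging and rank one perturbations}

Unless stated otherwise, $\Lambda$ is finite and $D,K\ge1$. The constants $c,C>0$ depend only on $f,D,K$ and may change from line to line. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $|\cdot|_\HS$ for the Hilbert--Schmidt norm. For a matrix-valued function $F$ of the potential, let
$$
\|F\|_2^2:=|\Lambda|^{-1}\,\E|F|_\HS^2.
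$$

\subsection{Spectral averaging}
We will use two standard consequences of $p\le\gamma^{-1}$, see \cite{AM,AW}. For every Borel set $I\subset\R$, every $E\in\R$, and all $a,b\in\Lambda$,
\begin{equation}\label{eq_wegner}
\E\langle\delta_a,\one_I(H)\delta_a\rangle\le\gamma^{-1}|I|,
\end{equation}
\begin{equation}\label{eq_fm}
\E|(H-E)^{-1}(a,b)|^{1/2}\le C.
\end{equation}
The measure $\Sigma$ is symmetric. Since $\|v\|\le D$, it satisfies
\begin{equation}\label{eq_marginal}
\Sigma(\R^2)\le D^2,\qquad\Sigma(I\times\R)\le D^2\gamma^{-1}|I|.
\end{equation}
For a function $\varphi$ on $\R^2$ define
$$
\varphi[v]:=\sum_{j,l}\varphi(E_j,E_l)P_jvP_l,\qquad P_j=\psi_j\psi_j^T.
$$
Then $\|\varphi[v]\|_2^2=\int|\varphi|^2\,d\Sigma$, and $[H,\varphi[v]]$ corresponds to the function $(E-E')\varphi$. If $\varphi$ is real and symmetric, then $\varphi[v]$ is real and antisymmetric.

\subsection{Resolvent estimates}
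For $z=E+i\ep$, $\ep>0$, let
$$
G:=(H-z)^{-1},\qquad h:=\bigl((H-E)^2+\ep^2\bigr)^{-1/2}.
$$
The matrix $G$ is symmetric, $h$ is real symmetric, and $G^*G=h^2$. Let $\pi_a=\delta_a\delta_a^T$. Objects associated with a second operator $H'$ will carry a prime. If $H'=H+s\pi_b$, the resolvent identity gives
\begin{equation}\label{eq_rank_one}
G\delta_a=G'\delta_a+sG_{ab}\,G'\delta_b,\qquad G'_{aa}=G_{aa}-\frac{sG_{ab}^2}{1+sG_{bb}},\qquad \frac1{G'_{bb}}=\frac1{G_{bb}}+s.
\end{equation}

\begin{lemma}\label{lemma_poisson}
For real symmetric $H,H'$ and any matrix $A$,
$$
\int_\R|h'Ah|_\HS^2\,dE\le\frac{\pi}{2\ep^3}|A|_\HS^2,\qquad
\int_\R|h'(H'A-AH)h|_\HS^2\,dE\le\frac{2\pi}{\ep}|A|_\HS^2.
$$
\end{lemma}
\begin{proof}
Expand $A$ in eigenvectors of $H'$ on the left and of $H$ on the right, and use
\begin{equation}\label{eq_poisson}
\int_\R\frac{dE}{((E_1-E)^2+\ep^2)((E_2-E)^2+\ep^2)}=\frac{2\pi}{\ep\,((E_1-E_2)^2+4\ep^2)}.\qedhere
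\end{equation}
\end{proof}

The next lemma is a form of Kato smoothness \cite{Kato}.

\begin{lemma}\label{lemma_kato}
For any matrix $A$ and $a\in\Lambda$,
$$
\int_{\{E\colon|G_{aa}|\le1\}}|AG\delta_a|^2\,dE\le4\pi|A|_\HS^2.
$$
\end{lemma}
\begin{proof}
Let $\widetilde G=(H-i\pi_a-z)^{-1}$. Then $G\delta_a=(1-iG_{aa})\widetilde G\delta_a$, and $|1-iG_{aa}|\le2$ on the domain of integration. For a vector $g$, let $g_t=e^{it(H+i\pi_a)}g$. We have $\frac d{dt}|g_t|^2=-2|g_t(a)|^2$ and
$$
\langle g,\widetilde G\delta_a\rangle=i\int_0^\infty e^{itz}\langle g_t,\delta_a\rangle\,dt.
$$
Plancherel's theorem gives $\int|\langle g,\widetilde G\delta_a\rangle|^2\,dE\le\pi|g|^2$. It remains to sum over the rows of $A$.
\end{proof}

\section{A Bernstein inequality for functions of the operator}

Fix $R\ge1$; in this section the constants may also depend on $R$. For a matrix-valued function $F$ on $\R^\Lambda$, define
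\begin{equation}\label{eq_douglas}
\cD_a(F):=\E\int_{-R}^R\int_{-R}^R\frac{\bigl|F|_{V_a=x}-F|_{V_a=x'}\bigr|_\HS^2}{(x-x')^2}\,dx\,dx',\qquad
\cD(F):=\frac1{|\Lambda|}\sum_{a\in\Lambda}\cD_a(F).
\end{equation}
Since the potential is unbounded, we will expand in Cayley variables. Let $M=3D$, and associate to $x\in\R$ the angle $\theta\in(-\pi,\pi)$ and the number $\zeta$ given by
\begin{equation}\label{eq_cayley}
x=M\tan(\theta/2),\qquad\zeta=e^{i\theta}=\frac{M+ix}{M-ix}.
\end{equation}

\subsection{Functions of one variable}
Let $\cP_n\subset L^2(\R,p\,dx)$ be the span of $\{\zeta^j\colon|j|\le n\}$. The union of these spaces is dense. Let $\cN$ be the self-adjoint operator that vanishes on $\cP_0$ and equals $n$ on $\cP_n\ominus\cP_{n-1}$.

\begin{lemma}\label{lemma_one_variable}
For every $g$ in the form domain of $\cN$,
$$
\int_{-R}^R\int_{-R}^R\frac{|g(x)-g(x')|^2}{(x-x')^2}\,dx\,dx'\le C\langle g,\cN g\rangle_{L^2(p)}.
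$$
\end{lemma}
\begin{proof}
We first check that
\begin{equation}\label{eq_local_bernstein}
\|g\|_{L^2[-R,R]}\le C\|g\|_{L^2(p)},\qquad\|dg/dx\|_{L^2[-R,R]}\le Cn\|g\|_{L^2(p)},\qquad g\in\cP_n.
\end{equation}
The first bound follows from \eqref{eq_p}. For the second, let $s=\sin(\theta/2)$. The even and odd parts of $g$ have the form $q_0(s)$ and $\cos(\theta/2)q_1(s)$, with polynomials $q_0,q_1$ of degree at most $2n$. Both parts are bounded by $C\|g\|_{L^2(p)}$ in $L^2[-2R,2R]$. The Legendre expansion of a polynomial $q$ of degree $N$ gives
$$
\int_{-1}^1(1-s^2)|dq/ds|^2\,ds\le N(N+1)\int_{-1}^1|q|^2\,ds.
$$
We rescale this to the interval of $s$ that corresponds to $|x|\le2R$, and obtain \eqref{eq_local_bernstein}.

By Fatou's lemma, it suffices to prove the lemma for $g\in\bigcup_n\cP_n$. Write $g=\mathrm{const}+\sum_{j\ge0}g_j$, where $g_j$ is the component of $g$ with $2^j\le\cN<2^{j+1}$, and let $\beta_j=\|g_j\|_{L^2(p)}$. For $0<r<2R$, \eqref{eq_local_bernstein} gives
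$$
\|g_j(\cdot+r)-g_j\|_{L^2[-R,R-r]}\le C\min(1,2^jr)\beta_j.
$$
Therefore the double integral does not exceed
$$
C\sum_{i,j}\beta_i\beta_j\int_0^\infty\min(1,2^ir)\min(1,2^jr)\frac{dr}{r^2}
\le C\sum_{i,j}\frac{2+|i-j|}{2^{|i-j|/2}}\,(2^{i/2}\beta_i)(2^{j/2}\beta_j).
$$
By the Schur test, this is at most $C\sum_j2^j\beta_j^2\le C\langle g,\cN g\rangle$.
\end{proof}

\subsection{Functions of the operator}
From now on, $\theta$ and $\theta'$ denote the angles associated by \eqref{eq_cayley} to the energies $E$ and $E'$.

\begin{prop}\label{prop_bernstein}
Let $\varphi(E,E')$ be a trigonometric polynomial of degree at most $k\ge1$ in each of $\theta,\theta'$, and let $F=\varphi[v]$. Then
$$
\cD(F)\le Ck\|F\|_2^2+C2^{-k}\sup|\varphi|^2.
$$
\end{prop}
\begin{proof}
Let $\cN_a$ be the operator $\cN$ acting in the variable $V_a$, and let $F^{(n)}$ be the component of $F$ in the eigenspace $\sum_a\cN_a=n$. Applying Lemma \ref{lemma_one_variable} to each entry and each variable, we get
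\begin{equation}\label{eq_tensor}
\cD(F)\le C\sum_nn\|F^{(n)}\|_2^2.
\end{equation}

Let $U=(M+iH)(M-iH)^{-1}$, and let $\zeta$ now be the diagonal matrix of the Cayley variables of the $V_a$. Since $(M-iV)^{-1}=(1+\zeta)/(2M)$, we have $U=U(1)$, where
$$
U(\lambda):=2M(1-iR_\lambda\Delta)^{-1}R_\lambda-1,\qquad R_\lambda:=\frac{1+\lambda\zeta}{2M}.
$$
For $|\lambda|\le2$ we have $\|R_\lambda\Delta\|\le1/2$. Thus $U(\lambda)$ is analytic there, with $\|U(\lambda)\|\le7$, and its $n$th Taylor coefficient is a homogeneous polynomial of degree $n$ in the variables $\zeta_a$. The same holds for $U^{-1}$, with $\bar\zeta_a$ in place of $\zeta_a$.

The matrix $F$ is a sum of at most $(2k+1)^2\le9^k$ terms $\widehat\varphi(j,l)\,U^jvU^l$ with $|j|,|l|\le k$. Insert $\lambda$ into each factor $U^{\pm1}$ and use Cauchy's estimates. This gives $F=\sum_{n\ge0}F_n$, where $F_n$ is a polynomial of total degree $n$ in $\zeta_a,\bar\zeta_a$, and
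$$
\|F_n\|\le D\sup|\varphi|\cdot441^k\,2^{-n}
$$
for every potential. The entries of $F_n$ lie in the subspace $\sum_a\cN_a\le n$. Consequently,
$$
\|F^{(n)}\|_2\le\sum_{l\ge n}\|F_l\|_2\le2D\sup|\varphi|\cdot441^k\,2^{-n}.
$$
Since $441^2<4^{10}/5$, the terms of \eqref{eq_tensor} with $n>10k$ sum to at most $C2^{-k}\sup|\varphi|^2$. The remaining ones sum to at most $Ck\|F\|_2^2$.
\end{proof}

\section{Proofs of the main results: statement of the main lemma and its consequences}

In this section we state the main lemma and derive Theorems \ref{th_transport}--\ref{th_current} from it. The lemma itself is proved in Section \ref{sec_lemma}.

\subsection{The main lemma}

\begin{lemma}\label{lemma_main}
There are $R$ and $C$, depending only on $f,D,K$, with the following property. Let $u$ be a bounded measurable function on $\R^\Lambda$ whose values are real antisymmetric matrices, and let $y=[H,u]$. Then, for $0<\ep\le1$ and with $\cD$ defined by \eqref{eq_douglas},
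$$
\|u\one_{[-K,K]}(H)\|_2^2\le C\left(\ep\cD(u)+\ep^{-1}\cD(y)+\ep^{-2}\|y\|_2^2+\ep\|u\|_2^2\right).
$$
\end{lemma}

Antisymmetry is essential here. A function of $H$ is a symmetric matrix with $y=0$, and the inequality fails for it as $\ep\to0$.

\subsection{Proof of Theorem \ref{th_current}}
Let
$$
F_k(t):=\left(\frac{\sin(kt/2)}{k\sin(t/2)}\right)^2
$$
be the Fej\'er kernel normalized by $F_k(0)=1$. It is a trigonometric polynomial of degree $k-1$. Let $\theta_0$ be the angle of $E_0$, and for integers $k\ge m\ge1$ put
$$
\kappa(\theta):=\cos^2(\theta/2)F_m(\theta-\theta_0),\qquad
\varphi:=\kappa(\theta)\kappa(\theta')F_k(\theta-\theta'),\qquad u:=\varphi[v].
$$
Then $u$ is real and antisymmetric, and $y=[H,u]$ corresponds to
\begin{equation}\label{eq_y_kernel}
(E-E')\varphi=M\sin\frac{\theta-\theta'}2\cos\frac\theta2\cos\frac{\theta'}2\,F_m(\theta-\theta_0)F_m(\theta'-\theta_0)F_k(\theta-\theta').
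\end{equation}
Both $\varphi$ and \eqref{eq_y_kernel} are trigonometric polynomials of degree at most $2k$ in each variable, bounded by $M$.

Apply Lemma \ref{lemma_main} with $K+1$ in place of $K$ and with $\eta/k$ in place of $\ep$, where $\eta\in(0,1)$. Proposition \ref{prop_bernstein} yields
$$
\|u\one_{[-K-1,K+1]}(H)\|_2^2\le C\left(\eta\|u\|_2^2+\eta^{-2}k^2\|y\|_2^2+\eta^{-1}k2^{-k}\right).
$$
For $|E|>K+1$ we have $F_m(\theta-\theta_0)\le Cm^{-2}$, so the left hand side is at least $\|u\|_2^2-Cm^{-4}$. Fixing $\eta$ so that $C\eta\le1/2$, we arrive at
\begin{equation}\label{eq_gap}
\|u\|_2^2\le Ck^2\|y\|_2^2+Cm^{-4}.
\end{equation}

Let $\nu$ be the image of $\kappa(\theta)^2\kappa(\theta')^2\,d\Sigma$ under the map $t=\theta-\theta'$, with $t$ taken modulo $2\pi$ in $[-\pi,\pi)$. It does not depend on $k$, and its total mass is at most $C/m$ by \eqref{eq_marginal}. We have $\|u\|_2^2=\int F_k^2\,d\nu$. Set $\omega_k(t):=\min\{(kt)^2,(kt)^{-2}\}$, so that
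$$
k^2\sin^2(t/2)F_k(t)^2=\sin^2(kt/2)F_k(t)\le C\omega_k(t)\le C.
$$
In the region $|E|,|E'|\le K+1$, the cosines in \eqref{eq_y_kernel} are bounded from below. Outside of it, one of the factors $F_m$ is at most $Cm^{-2}$. Hence
$$
k^2\|y\|_2^2\le C\int\omega_k\,d\nu+Cm^{-4}.
$$
Now consider
$$
B_k:=\int\frac{d\nu(t)}{1+k^2t^2}.
$$
The pointwise inequalities
$$
\frac1{1+k^2t^2}\le CF_k(t)^2+\omega_k(t),\qquad\frac1{1+k^2t^2}-\frac1{1+4k^2t^2}\ge\frac3{10}\,\omega_k(t),
$$
together with \eqref{eq_gap}, give $B_k\le C(B_k-B_{2k})+Cm^{-4}$. In other words,
$$
B_{2k}\le(1-c)B_k+Cm^{-4}.
$$
Since $B_m\le C/m$, there is $\sigma_0\in(0,1]$ such that
\begin{equation}\label{eq_iterated}
B_k\le Cm^{-1}(m/k)^{\sigma_0}+Cm^{-4},\qquad k=2^jm,\quad j\ge0.
\end{equation}

Suppose first that $\rho^2\le\ep\le\rho$. Take $m=\lceil1/\rho\rceil$, and let $k=2^jm$ with the largest $j$ such that $2^j\le\rho/\ep$. Recall that $|d\theta/dE|\le2/M\le2/3$. On the set in Theorem \ref{th_current}, we therefore have $m|\theta-\theta_0|\le8/3$, $m|\theta'-\theta_0|\le8/3$, and $k|t|\le2$. In particular, $\kappa(\theta),\kappa(\theta')\ge c$ there. By \eqref{eq_iterated}, the measure of this set is at most
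$$
CB_k\le C\rho(\ep/\rho)^{\sigma_0}+C\rho^4\le C\rho(\ep/\rho)^{\sigma_0}.
$$
If $\ep<\rho^2$, cover $[E_0-\rho,E_0+\rho]$ by $C\rho/\sqrt\ep$ intervals of radius $\sqrt\ep$, and apply the previous case, with $K+1$ in place of $K$, to each of them. The result is $C\rho\,\ep^{\sigma_0/2}$. Thus the theorem holds with $\sigma=\sigma_0/2$.\qed

\medskip
A dyadic decomposition in $|E-E'|$, with \eqref{eq_marginal} used for $|E-E'|>\rho$, gives the following form of the theorem:
\begin{equation}\label{eq_current_smooth}
\int_{|E-E_0|\le\rho}\frac{\ep^2}{(E-E')^2+\ep^2}\,d\Sigma\le C\rho(\ep/\rho)^\sigma,\qquad0<\ep\le\rho\le1.
\end{equation}

\subsection{Proof of Theorem \ref{th_transport}}
Let $X$ be one of the coordinates on $\Z^d$, and let $J_t=\int_0^te^{isH}ve^{-isH}\,ds$. Since $v$ is bounded, $e^{-itH}$ preserves the domain of $X$, and $e^{itH}Xe^{-itH}=X+iJ_t$. Writing $\chi(H)$ as a Fourier integral, we also see that $\|[X,\chi(H)]\|\le C_\chi$. As $X\delta_0=0$,
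$$
|Xe^{-itH}\chi(H)\delta_0|\le C_\chi+|J_t\chi(H)\delta_0|.
$$
For a cube $\Lambda$, let $J_t^\Lambda$ be defined using $H_\Lambda$. When the cubes exhaust $\Z^d$, the operators $H_\Lambda$ converge to $H$ in the strong resolvent sense. By dominated convergence and translation invariance,
$$
\E|J_t\chi(H)\delta_0|^2=\lim_{\Lambda}\|J_t^\Lambda\chi(H_\Lambda)\|_2^2
=\lim_\Lambda\int|\chi(E')|^2\,\frac{4\sin^2(t(E-E')/2)}{(E-E')^2}\,d\Sigma.
$$
The last fraction is at most $5t^2/(1+t^2(E-E')^2)$. For $|t|\ge1$, use the symmetry of $\Sigma$ and apply \eqref{eq_current_smooth} with $\rho=1$, $\ep=1/|t|$ to finitely many intervals covering $[-K,K]$. This gives the bound $C_\chi|t|^{2-\sigma}$. The case $|t|\le1$ is trivial, and it remains to sum over the coordinates.\qed

\subsection{Proof of Theorem \ref{th_strip}}
For an integer interval $I$, let $G_I(i,j)$ be the $W\times W$ block of $(H_{I\times S}-E)^{-1}$ between the slices $\{i\}\times S$ and $\{j\}\times S$. At a fixed real $E$ it is almost surely defined. By \eqref{eq_fm} and Jensen's inequality,
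\begin{equation}\label{eq_block}
\E\|G_I(i,j)\|^{1/2}\le CW^2,\qquad\E\log_+\|G_I(i,j)\|\le C_0\log(2W).
\end{equation}
Let
$$
g(N,E):=\E\log\|G_{[1,N]}(1,N)\|.
$$
A solution with $\psi_0=0$ satisfies $\psi_1=-G_{[1,N]}(1,N)\psi_{N+1}$. Thus $\Phi_N$ expands a $W$-dimensional subspace by at least $\|G_{[1,N]}(1,N)\|^{-1}$, and $\E\log s_W(\Phi_N)\ge-g(N,E)$. The resolvent identity gives
$$
G_{[1,N]}(1,N)=G_{[1,n-1]}(1,n-1)\,G_{[1,N]}(n,n)\,G_{[n+1,N]}(n+1,N),\qquad1<n<N,
$$
so that $g(N+\ell+1,E)\le g(N,E)+g(\ell,E)+C_0\log(2W)$. Iterating, we obtain the finite volume criterion
\begin{equation}\label{eq_criterion}
L_W(E)\ge\frac{-g(\ell,E)-C_0\log(2W)}{\ell+1},\qquad\ell\ge1.
\end{equation}
Theorem \ref{th_strip} now follows from the next proposition with $A=C_0+1$.

\begin{prop}\label{prop_finite}
Under the assumptions of Theorem $\ref{th_strip}$, for every $A>0$ there is $C=C(f,D,K,A)$ such that, for every $|E_0|\le K$, some $\ell\le(2W)^C$ satisfies $g(\ell,E_0)\le-A\log(2W)$.
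\end{prop}
\begin{proof}
Let $L\ge3$ be an integer, $I=[1,3L]$, $\Lambda=I\times S$, and $X(n,s)=n$. Put
$$
\beta=\sigma/18,\qquad\rho=L^{-2/3},\qquad\ep=L^{-1-\beta}.
$$
We will call an estimate \emph{likely} if it holds with probability at least $0.99$.

\emph{Step 1: complex energy.} For $G=(H-E-i\ep)^{-1}$ we have $[X,G]=GvG$, and hence
$$
\int_{|E-E_0|\le\rho}\ep^3\|[X,G]\|_2^2\,dE=\int\!\!\int_{|E-E_0|\le\rho}\frac{\ep^3\,dE}{((E_1-E)^2+\ep^2)((E_2-E)^2+\ep^2)}\,d\Sigma(E_1,E_2).
$$
By \eqref{eq_poisson} and \eqref{eq_current_smooth}, the region $|E_1-E_0|\le2\rho$ contributes at most $C\rho(\ep/\rho)^\sigma$. In the remaining region the inner integral is at most $4\pi\ep^2(E_1-E_0)^{-2}$, and \eqref{eq_marginal} bounds the contribution by $C\ep^2/\rho$. So there is a deterministic $E$, with $|E-E_0|\le\rho$, for which
$$
\E\sum_{a,b}(X_a-X_b)^2|G_{ab}|^2\le CWL\,\ep^{-3}L^{-\sigma/3}.
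$$
There are $L^2$ pairs of slices with $i\le L$, $j>2L$, and each has $j-i>L$. For one such pair, which we now fix,
$$
\E|G(i,j)|_\HS^2\le CW(\ep L)^{-3}L^{-\sigma/3}=CWL^{-3\beta}.
$$
Thus the estimate $\|G(i,j)\|\le CWL^{-\beta}$ is likely.

\emph{Step 2: real energy.} Let $G_I=(H-E)^{-1}$. We have $G-G_I=i\ep\,G_IG$ and $|G\delta_b|\le|G_I\delta_b|$, and therefore
$$
\|G(i,j)-G_I(i,j)\|\le\ep\sum_a|G_I\delta_a|^2,
$$
where $a$ runs over the two slices. By \eqref{eq_wegner}, it is likely that $H$ has no eigenvalue within $\eta=c/(WL)$ of $E$. On this event,
$$
|G_I\delta_a|^2=\langle\delta_a,(H-E)^{-2}\one_{\{|H-E|\ge\eta\}}\delta_a\rangle,
$$
and the expectation of the right hand side is at most $2/(\gamma\eta)$, again by \eqref{eq_wegner}. Markov's inequality and Step 1 show that, with probability at least $0.97$,
\begin{equation}\label{eq_real}
\|G_I(i,j)\|\le CWL^{-\beta}+C\ep W^2L\le CW^2L^{-\beta}.
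\end{equation}

\emph{Step 3: removing the ends.} Let $I'=[i+1,3L]$ and $I''=[i+1,j-1]$. Two applications of the resolvent identity give
$$
G_{I''}(i+1,j-1)=G_I(i,i)^{-1}\,G_I(i,j)\,G_{I'}(j,j)^{-1}.
$$
By the Schur complement formula, each of the two inverses equals the restriction of $H-E$ to a slice, minus at most two diagonal blocks of Green's functions of adjacent intervals. By \eqref{eq_block} and the moment condition in \eqref{eq_f3}, a bound $(2W)^C$ is likely for each of these at most six matrices. Let $\ell=j-i-1\le3L$. Using \eqref{eq_real} and translation invariance, we conclude that
\begin{equation}\label{eq_end_to_end}
\|G_{[1,\ell]}(1,\ell)\|\le(2W)^CL^{-\beta}
\end{equation}
at the energy $E$, with probability at least $0.9$.

\emph{Step 4: shifting the energy.} Replacing $E$ by $E_0$ amounts to translating at most $3WL$ independent variables by at most $\rho$. The squared Hellinger distance is subadditive under products. Hence the total variation distance between the two laws is at most
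$$
\sqrt{3WL}\,\rho\,\|d\sqrt p/dx\|_{L^2(\R)}\le CW^{1/2}L^{-1/6}.
$$
Take $L=\lceil(2W)^{C'}\rceil$ with $C'$ large. Then this distance is less than $0.4$, and the right hand side of \eqref{eq_end_to_end} is less than $1$. So \eqref{eq_end_to_end} holds at $E_0$ with probability at least $1/2$. Together with \eqref{eq_block}, this gives
$$
g(\ell,E_0)\le\tfrac12\bigl(C\log(2W)-\beta\log L\bigr)+C_0\log(2W),
$$
which is at most $-A\log(2W)$ if $C'$ is large enough.
\end{proof}

\subsection{Some extensions: deterministic backgrounds and skew-shifts}

\begin{remark}
The proof of Theorem \ref{th_current} uses only independence of the $V_a$ and the bounds \eqref{eq_p}, uniformly in $a$. It therefore applies to $H+B$ for any bounded real diagonal $B$, with constants that also depend on $\|B\|$. Consequently, Theorem \ref{th_transport} holds in the presence of a bounded ergodic background, such as the quasiperiodic sawtooth $\lambda\{x+n\cdot\omega\}$, with $\E$ including the average over $x$.
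\end{remark}

Independence is needed in Theorem \ref{th_strip} only at the finite scale of Proposition \ref{prop_finite}. This gives a consequence for deterministic monotone potentials.

\begin{cor}
On $\Z\times S$, let $f(x)=-\lambda\cot\pi x$ with $\lambda>0$, and take the skew-shift phases
$$
x_{(n,s)}=\alpha_sn^q+\sum_{j=0}^{q-1}c_{s,j}n^j\mod1.
$$
Here $\alpha_s\in\R$ are arbitrary, and $\E$ is the Haar average over $(c_{s,j})\in(\R/\Z)^{qW}$. There is $C=C(\lambda,D,K)$ such that $L_W(E)\ge(2W)^{-C}$ whenever $|E|\le K$ and $q\ge(2W)^C$.
\end{cor}
\begin{proof}
The potential is stationary in $n$. The phases in any $q$ consecutive slices are independent and uniform, so Proposition \ref{prop_finite} remains valid for $q\ge(2W)^C$. To obtain \eqref{eq_criterion}, we only need \eqref{eq_fm}.

Add a common $x$ to all phases, which preserves their joint law. For $\im x>0$ we have $\im f>0$. Thus, for a unit vector $\xi$, the function $x\mapsto\langle\xi,(H_{I\times S}(x)-E)^{-1}\xi\rangle$ is analytic and periodic, takes values in the lower half-plane, and has a limit of modulus at most $1/\lambda$ as $\im x\to+\infty$. By Kolmogorov's inequality, the square root of its modulus has average at most $\sqrt{2/\lambda}$ over real $x$. Polarization gives \eqref{eq_fm}.
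\end{proof}

\section{Proof of the main lemma}\label{sec_lemma}

Let $z=E+i\ep$ with $|E|\le K$, and define
$$
\mu_a:=\ep|uG\delta_a|^2,\qquad\cM:=\frac1{|\Lambda|}\sum_a\E\int_{-K}^K\mu_a\,dE.
$$
We have $\sum_a\mu_a=\tr(u^*u\,\ep h^2)$. The integral $\int_{-K}^K\ep\,((E-E')^2+\ep^2)^{-1}dE$ is always at most $\pi$, and it is at least $1$ for $|E'|\le K$. Therefore
\begin{equation}\label{eq_mass}
\|u\one_{[-K,K]}(H)\|_2^2\le\cM\le\pi\|u\|_2^2<\infty.
\end{equation}
A constant $0<\delta\le1/(8D^2)$ will be fixed at the end. Set
$$
K_1:=K+4D^2,\qquad R:=K_1+1/\delta.
$$
For each potential and each $E$, we divide the sites $a$ into three classes:
\begin{enumerate}
\item \emph{large potential}: $|V_a-z|\ge4D$;
\item \emph{resonant}: $|V_a-z|<4D$ and $|G_{aa}|\ge\delta$;
\item \emph{anti-resonant}: $|V_a-z|<4D$ and $|G_{aa}|<\delta$.
\end{enumerate}
Let $\cM=\cM_1+\cM_2+\cM_3$ be the corresponding decomposition. The second class is the essential one, and it is the only place where antisymmetry is used. The other two will be shown to carry a small fraction of $\cM$, up to admissible errors. All constants $C$ below are independent of $\delta$, which enters the error terms only through the parameter $R$ in $\cD$.

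\subsection{Sites with large potential}
Applying $uG$ to $(H-z)\delta_a$, we get
$$
(V_a-z)\,uG\delta_a=u\delta_a-\sum_{b\sim a}uG\delta_b.
$$
For a site of the first class, this implies
$$
\mu_a\le\frac1{8D^2}\Bigl(\ep|u\delta_a|^2+D\sum_{b\sim a}\mu_b\Bigr).
$$
Summing over $a$ and integrating, we obtain
\begin{equation}\label{eq_m1}
\cM_1\le\tfrac18\cM+C\ep\|u\|_2^2.
\end{equation}

\subsection{Resonant sites}
Replace $V_a$ by $x'=V_a+s$, $s\ne0$, so that $H'=H+s\pi_a$. The relations $[H,u]=y$ and $[H',u']=y'$ give
\begin{equation}\label{eq_difference}
s(u'\pi_a-\pi_au)=H'(u'-u)-(u'-u)H-(y'-y).
\end{equation}
Let $T:=h'(u'\pi_a-\pi_au)h$. By \eqref{eq_difference} and Lemma \ref{lemma_poisson},
\begin{equation}\label{eq_t_upper}
\int_\R\ep^2|T|_\HS^2\,dE\le\frac{4\pi\ep|u'-u|_\HS^2+\pi\ep^{-1}|y'-y|_\HS^2}{s^2}.
\end{equation}

To bound $T$ from below, introduce the real vectors $\phi=h\delta_a$ and $\alpha=hu\delta_a$, and their primed versions. Since $u^T=-u$,
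$$
T=\alpha'\phi^T+\phi'\alpha^T.
$$
Let $Q$ be the orthogonal projection onto $\phi^\perp$. Then $TQ=\phi'(Q\alpha)^T$, and so
$$
|\phi'|\,|Q\alpha|\le|T|_\HS.
$$
Next, $\alpha=u\phi+[h,u]\delta_a$. Because $u$ is antisymmetric and $\phi$ is real, $u\phi$ is orthogonal to $\phi$. Thus $|(1-Q)\alpha|\le|[h,u]\delta_a|$. Since also $|Gu\delta_a|=|\alpha|$, we have
$$
|uG\delta_a|\le|Q\alpha|+|[h,u]\delta_a|+|[G,u]\delta_a|.
$$
Square this inequality, multiply it by $\ep^2|\phi'|^2$, and use $\ep|\phi'|^2=\im G'_{aa}$. The result is
\begin{equation}\label{eq_t_lower}
\mu_a\im G'_{aa}\le3\ep^2|T|_\HS^2+3e_a\im G'_{aa},\qquad e_a:=\ep\bigl(|[h,u]\delta_a|^2+|[G,u]\delta_a|^2\bigr).
\end{equation}

By \eqref{eq_rank_one}, $G'_{aa}=(x'-\xi)^{-1}$, where $\xi=V_a-1/G_{aa}$ lies in the upper half-plane. If $a$ is resonant, then $|V_a|\le K_1$ and $|\xi|\le R$. The integral $\int_{-R}^R\im G'_{aa}\,dx'$ is the angle under which the segment $[-R,R]$ is seen from $\xi$. It therefore belongs to $[\pi/2,\pi]$, no matter how small $\im\xi$ is. Integrating \eqref{eq_t_lower} in $x'$ gives
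\begin{equation}\label{eq_resonant}
\mu_a\one_{\{a\text{ is resonant}\}}\le C\one_{\{|V_a|\le R\}}\int_{-R}^R\ep^2|T|_\HS^2\,dx'+Ce_a.
\end{equation}

The eigenvalues of $h$ are the moduli of those of $G$. Expanding in eigenvectors of $H$, we find $|[h,u]|_\HS\le|[G,u]|_\HS$. Moreover, $|[G,u]|_\HS=|GyG|_\HS=|hyh|_\HS$. By Lemma \ref{lemma_poisson},
$$
\sum_a\int_\R e_a\,dE\le\pi\ep^{-2}|y|_\HS^2.
$$
We now integrate \eqref{eq_resonant} in $E$ using \eqref{eq_t_upper}, take the expectation using $p\le\gamma^{-1}$, and sum over $a$:
\begin{equation}\label{eq_m2}
\cM_2\le C\left(\ep\cD(u)+\ep^{-1}\cD(y)+\ep^{-2}\|y\|_2^2\right).
\end{equation}

\subsection{Anti-resonant sites}
We will show that an anti-resonance at $a$ is destroyed by a small change of the potential at a suitable site $b$, and then compare $\mu_a$ with its values after the change.

Let $a$ be anti-resonant. The column $G\delta_a$ satisfies
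\begin{equation}\label{eq_column}
(V_b-z)G_{ab}+\sum_{c\sim b}G_{ac}=\delta_a(b),\qquad b\in\Lambda.
\end{equation}
For $b=a$, the first term has modulus at most $4D\delta\le1/2$. Hence $|G_{ac}|\ge1/(2D)$ for some $c\sim a$. Define
$$
w_{ab}:=(2D)^{-\dist(a,b)},\qquad\text{so that}\qquad\sum_bw_{ab}\le2.
$$
Choose $b$ to maximize $w_{ab}|G_{ab}|$. The maximum is at least $1/(4D^2)>\delta$, so $b\ne a$. By maximality, $|G_{ac}|\le2D|G_{ab}|$ for all $c\sim b$, and then \eqref{eq_column} gives $|V_b-z|\le2D^2$. Thus, for some $b\ne a$, the following event occurs:
$$
\cB_{ab}:=\left\{|G_{aa}|<\delta,\quad w_{ab}|G_{ab}|\ge\frac1{4D^2},\quad|V_b|\le K_1\right\}.
$$

Fix $a\ne b$. On $\cB_{ab}$, let
$$
r:=\frac1{2D|G_{ab}|}\le2Dw_{ab}\le1.
$$
For $|s|\le r$, let the primes refer to $H'=H+s\pi_b$. By \eqref{eq_rank_one},
$$
uG\delta_a=(u-u')G\delta_a+u'G'\delta_a+sG_{ab}\,u'G'\delta_b,\qquad|sG_{ab}|\le1.
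$$
Averaging over $s$, we obtain on $\cB_{ab}$
\begin{equation}\label{eq_compare}
\mu_a\le\frac3{2r}\int_{-r}^r(\mu'_a+\mu'_b)\,ds+\frac{3\ep}{2r}\int_{-r}^r|(u-u')G\delta_a|^2\,ds.
\end{equation}

\emph{The first term.} Fix $E$ and all values of the potential except $x=V_b$. Let $I\subset[-K_1,K_1]$ be the set of $x$ for which $\cB_{ab}$ occurs, and assume that it is not empty. By \eqref{eq_rank_one}, the map $x\mapsto G_{aa}$ is a M\"obius transformation with derivative $-G_{ab}^2$. It sends $\R$ injectively into a circle, and the part of a circle inside a disc of radius $\delta$ has length at most $2\pi\delta$. Therefore
$$
\int_I|G_{ab}|^2\,dx\le2\pi\delta,\qquad\int_I\frac{dx}r=2D\int_I|G_{ab}|\,dx\le C\delta w_{ab}.
$$
It follows that
$$
\int_I\frac3{2r}\int_{-r}^r(\mu'_a+\mu'_b)\,ds\;p(x)\,dx\le C\delta w_{ab}\int_{-K_1-1}^{K_1+1}(\mu_a+\mu_b)\,dx\le C\delta w_{ab}\int_\R(\mu_a+\mu_b)\,p(x)\,dx.
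$$
The last step uses the lower bound for $p$ on $[-K_1-1,K_1+1]$, an interval that does not depend on $\delta$. After averaging over the remaining variables, integrating in $E$, summing over $a,b$, and dividing by $|\Lambda|$, the first term of \eqref{eq_compare} contributes at most $C\delta\cM$ to $\cM_3$.

\emph{The second term.} The radius $r$ depends on $E$. To remove this dependence, note that
$$
\frac1r\one_{\{|s|\le r\}}\le\frac r{s^2}\one_{\{|s|\le1\}}\le\frac{2Dw_{ab}}{s^2}\one_{\{|s|\le1\}}.
$$
The matrix $u-u'$ does not depend on $E$, and $|G_{aa}|\le1$ on $\cB_{ab}$. By Lemma \ref{lemma_kato}, the integral of the second term over those $E$ for which $\cB_{ab}$ occurs is at most
$$
C\ep w_{ab}\one_{\{|V_b|\le K_1\}}\int_{-1}^1\frac{|u-u'|_\HS^2}{s^2}\,ds.
$$
Since $K_1+1\le R$, its expectation is at most $C\ep w_{ab}\cD_b(u)$. Summing over $a,b$ and combining the two terms, we get
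\begin{equation}\label{eq_m3}
\cM_3\le C\delta\cM+C\ep\cD(u).
\end{equation}

\subsection{Conclusion}
Fix $\delta\le1/(8D^2)$ so that $C\delta\le1/8$ in \eqref{eq_m3}; this also fixes $R$. Adding \eqref{eq_m1}, \eqref{eq_m2}, and \eqref{eq_m3}, we obtain
$$
\cM\le\tfrac14\cM+C\left(\ep\cD(u)+\ep^{-1}\cD(y)+\ep^{-2}\|y\|_2^2+\ep\|u\|_2^2\right).
$$
In view of \eqref{eq_mass}, this proves Lemma \ref{lemma_main}.\qed

\end{document}
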